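\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hcentering,top=1.5in,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title{Contact type hypersurfaces and rationally convex domains in four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that infinitely many hyperbolic homology spheres embed in the standard symplectic $\R^4$ as hypersurfaces of contact type, which answers a question of Mark and Tosun. We also prove a general existence theorem: the interior of any compact $2$-handlebody in an exact symplectic $4$-manifold is topologically isotopic to an increasing union of Weinstein domains. In $\C^2$ these domains can be taken strictly pseudoconvex and rationally convex. This extends a theorem of Cieliebak and Eliashberg to complex dimension two, where its smooth version is false. The main tool is a local model that changes the action of a Lagrangian double point by any prescribed amount. As an application, the $2$-sphere and the projective plane have topological embeddings in $\C^2$ with rationally convex image. In the opposite direction, a simply connected Weinstein domain in $\R^4$ must be contractible.
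\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Foliations by holomorphic curves of genus zero make symplectic fillings rigid. Gromov, Eliashberg and McDuff \cite{Gr,El,McD} used them to show that the ball is the only minimal filling of the standard $3$-sphere. Wendl \cite{We} extended the method to planar open books. Lisi--Van Horn-Morris--Wendl \cite{LVW} and Min--Roy--Wang \cite{MRW} carried it to planar spinal open books, whose minimal strong fillings are nearly Lefschetz fibrations. These are all Stein, by Breen--Roy--Wang \cite{BRW}.

This paper asks how much of that rigidity passes to the convex domains \emph{inside} a filling. The question is already open for the ball, where it becomes: which $3$-manifolds are hypersurfaces of contact type\footnote{A closed hypersurface has \emph{contact type} if it is transverse to a Liouville vector field defined near it. The boundary of a symplectically embedded Weinstein domain is an example.} in $(\R^4,\omega_{st})$, and which domains do they enclose? We find that these domains are far more flexible than the known obstructions suggested. Our theorems are stated in \S\ref{subsec:main}.

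\subsection{Scientific context}
Mark and Tosun \cite{MT} proved that no Brieskorn homology sphere, with its usual orientation, is a hypersurface of contact type in $\R^4$. Prompted by conjectures of Chen and Gompf, they asked whether any rational homology sphere other than $S^3$ is one \cite[Question 1.5]{MT}. The question is recalled as open in \cite[\S1.1]{BRW}, where the evidence is described as pointing to a negative answer.

The problem has a counterpart in complex analysis. A compact set $K\subset\C^n$ is \textbf{rationally convex} if every point outside $K$ lies on an algebraic hypersurface that misses $K$. By Duval and Sibony \cite{DS}, a strictly pseudoconvex domain is rationally convex exactly when its natural Weinstein structure is induced by a K\"ahler form on all of $\C^n$. Cieliebak and Eliashberg \cite{CE15} showed that for $n\geq3$ every compact domain in $\C^n$ built from handles of index at most $n$ is smoothly isotopic to a rationally convex one.

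\subsection{Past results in dimension four}
For $n=2$ that statement fails. By the adjunction inequality, $S^2\times D^2$ has no Stein structure. Nemirovski and Siegel \cite{NS} found in addition disk bundles that embed in $\C^2$ as strictly pseudoconvex domains, but not as rationally convex ones. Gompf \cite{Go05,Go23} proved that for \emph{pseudoconvexity} all obstructions disappear once topological isotopies are allowed. His constructions rest on totally real disks, which are plentiful. Symplectic or rational convexity calls for exact Lagrangian disks. In higher dimensions these come from the $h$-principle of Eliashberg and Murphy \cite{EMu}, which is false in dimension four.

Two earlier results show that some Lagrangian flexibility survives there. Lin \cite{Lin} constructed exact Lagrangian caps of positive genus for sufficiently stabilized Legendrian knots. Dimitroglou Rizell \cite{DR} approximated totally real concordances by Lagrangian concordances with stabilized ends.

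\subsection{Main results}\label{subsec:main}
We first answer the question of Mark and Tosun. Let $K\subset S^1\times S^2$ be a knot that generates the fundamental group. Attaching a $2$-handle to $S^1\times B^3$ along $K$ gives a contractible manifold, called a \textbf{Mazur manifold}.

\begin{mainthm}\label{thm:A}
For every such knot $K$ and every sufficiently negative framing, the Mazur manifold embeds in $(\R^4,\omega_{st})$ as a Weinstein domain. In particular, infinitely many hyperbolic integer homology spheres embed in $(\R^4,\omega_{st})$ as hypersurfaces of contact type.
\end{mainthm}

The second theorem is the four-dimensional case of the Cieliebak--Eliashberg theorem, in the topological category. A \textbf{$2$-handlebody} is a compact smooth $4$-manifold built from handles of index at most two.

\begin{mainthm}\label{thm:B}
Let $H$ be a $2$-handlebody smoothly embedded in a symplectic $4$-manifold $(X,\omega)$, with $\omega|_H$ exact. Then the inclusion of $\Int H$ is isotopic, through topological embeddings, to a homeomorphism onto an open set
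\[
U=\bigcup_{n\geq0}W_n\subset H,\qquad W_n\subset\Int W_{n+1},
\]
where each $W_n$ is a Weinstein domain for $\omega$. If $X=\C^2$, the $W_n$ can be chosen strictly pseudoconvex and rationally convex.
\end{mainthm}

For example, $\C^2$ contains a domain of holomorphy that is homeomorphic to $S^2\times\R^2$ and exhausted by rationally convex domains. Every finite $2$-complex embeds in $\R^4$ up to homotopy \cite{DRe}, so every such homotopy type occurs as well.

\subsection{Rationally convex surfaces}
Shafikov and Sukhov \cite{SS} used singular Lagrangian surfaces to embed every closed surface other than $S^2$ and $\R P^2$ in $\C^2$ as a rationally convex set. To our knowledge those two cases were open. Iterating Theorem \ref{thm:B} settles them.

\begin{mainthm}\label{thm:C}
Every smooth embedding of a closed surface in $\C^2$ is a uniform limit of topological embeddings with rationally convex image. In particular, $\C^2$ contains rationally convex sets homeomorphic to $S^2$ and to $\R P^2$.
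\end{mainthm}

\subsection{The remaining rigidity}
Gompf \cite{Go13} found compact strictly pseudoconvex domains in $\C^2$ that are homotopy equivalent to $S^2$. This has no symplectic analogue.

\begin{mainthm}\label{thm:D}
If $W\subset(\R^4,\omega_{st})$ is a connected Weinstein domain with $b_1(W)=0$, then $b_2(W)=0$. In particular, a simply connected Weinstein domain in $\R^4$ is contractible.
\end{mainthm}

So the infinite union in Theorem \ref{thm:B} cannot be replaced by one compact domain, even if we only ask for the right homotopy type.

\subsection{Organization}
Background on convex domains and Lagrangian surfaces is in \S\ref{sec:symp}, and background on Casson handles is in \S\ref{sec:casson}. In \S\ref{sec:model} we give the local model and use it to construct immersed Lagrangian disks whose double points have action zero. In \S\ref{sec:construction} we attach these disks to convex domains and prove Theorems \ref{thm:B} and \ref{thm:C}. The overall scheme there, replacing $2$-handles by Casson handles, is Gompf's \cite{Go05}. Theorems \ref{thm:A} and \ref{thm:D} are proved in \S\ref{sec:spheres}, which depends only on \S\ref{sec:symp}. The key input to Theorem \ref{thm:A} is the approximation theorem of \cite{DR}, of which we include a short proof.

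\section{Background: Contact and symplectic topology}\label{sec:symp}

Throughout, $(X,\omega=d\Theta)$ is an exact symplectic $4$-manifold without boundary. Corners are rounded without comment. We refer to \cite{CE12} for Weinstein structures.

\subsection{Convex domains}
A \textbf{Weinstein domain} in $X$ is a compact domain $V$ with a primitive $\lambda$ of $\omega$ near $V$, whose Liouville field points out of $V$ and is gradient-like for a Morse function having $\partial V$ as its top level. We call $V$ \textbf{exact} if $\lambda=\Theta-dF$ for some function $F$.

On $\C^2$ we put $\Phi=|z|^2$ and $\Theta=d^c\Phi$, where $d^cu=-du\circ i$. Then $\omega=4\omega_{st}$, and $d^c\Rea g=d\Ima g$ for holomorphic $g$.

\begin{definition}
A compact domain $V\subset\C^2$ is a \textbf{K\"ahler domain} if it has a defining function $\varphi=\Phi-\Rea g$ with $g$ holomorphic near $V$.
\end{definition}

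Such a domain is strictly pseudoconvex. The form $\lambda=d^c\varphi$ equals $\Theta-dF$ with $F=\Ima g$, and its Liouville field is the gradient of $\varphi$. After a small perturbation in the interior, $V$ is thus an exact Weinstein domain. Round balls are K\"ahler domains.

\begin{definition}
Let $V$ be an exact Weinstein domain. Let $P\subset X\setminus\Int V$ be a compact isotropic submanifold with no closed components and with $\partial P=P\cap\partial V$. We say that $P$ is \textbf{attached exactly} if it is tangent to the Liouville field near $\partial P$, and $F$ extends from a collar of $\partial P$ to a primitive of $\Theta|_P$.
\end{definition}

A \textbf{regular neighborhood} of $V\cup P$ will mean a compact neighborhood obtained from the union of $V$ and a thin tube around $P$ by a $C^0$-small smooth isotopy supported near $\partial V\cup P$.

\begin{lemma}[{\cite{Wei}, \cite[\S2]{EGL}}]\label{lem:weinstein}
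If $P$ is attached exactly to $V$, then $V\cup P$ has arbitrarily small regular neighborhoods that are exact Weinstein domains.
\end{lemma}

This is Weinstein's handle attachment, applied along a handle decomposition of $P$. The new Liouville form equals $\lambda$ on $V$ and vanishes on $P$, so the new domain is exact.

\subsection{Fronts}\label{subsec:fronts}
A Legendrian knot has a neighborhood in $J^1S^1$, with contact form $\alpha=dz-p\,dq$. On the symplectization we use $\lambda=t\alpha$ with $t>0$. Setting $u=z$ and $v=tp$ gives
\[
\lambda=d(tu)-\beta,\qquad \beta=u\,dt+v\,dq.
\]
This identifies the symplectization with $T^*(\R_+\times S^1)$.

\begin{lemma}\label{lem:front}
Let $\theta\mapsto(q,p,z)$ be an embedded Legendrian curve. Let $G(t,q)$ and $\eps(t)$ be smooth functions such that $\eps$ and $\eps'$ never vanish. Then
\[
(t,\theta)\longmapsto\big(t,\ q,\ u=G_t+\eps'z,\ v=G_q+\eps p\big)
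\]
is a Lagrangian embedding.
\end{lemma}

\begin{proof}
The same formula defines a diffeomorphism $(t,q,p,z)\mapsto(t,q,u,v)$, so the map is an embedding. It pulls $\beta$ back to $d(G+\eps z)$.
\end{proof}

We call this surface the Lagrangian with \textbf{front} $G+\eps z$. A front $\kappa tz$, with $\kappa$ constant, gives a cylinder tangent to the Liouville field.

\subsection{Lagrangian immersions}
We need the following case of the Gromov--Lees theorem. It is the relative $h$-principle for Legendrian immersions in $O\times\R$; see \cite[Chapter 16]{EMi}.

\begin{theorem}\label{thm:GL}
Let $O\subset X$ be open and contractible, and let $f$ be a Lagrangian immersion of a collar of $\partial D^2$ into $O$ with $\oint f^*\Theta=0$. In trivializations of $TD^2$ and $TO$, the complexified differential of $f$ along $\partial D^2$ is a loop in $GL_2(\C)$. If this loop is contractible, then the germ of $f$ along $\partial D^2$ extends to a Lagrangian immersion $D^2\to O$.
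\end{theorem}

An immersion is \textbf{generic} if its only singularities are transverse interior double points. A \textbf{finger move} pushes one sheet along an arc and through another sheet, creating two double points. Up to isotopy it depends only on the arc \cite[Chapter 1]{FQ}.

\begin{lemma}\label{lem:finger}
Up to smooth isotopy, any finger move on a generic Lagrangian immersion can be performed through Lagrangian immersions, in an arbitrarily small neighborhood of its arc.
\end{lemma}

\begin{proof}
Take the arc transverse to the two sheets. By the isotropic neighborhood theorem there are Darboux coordinates near it in which it is the segment $0\leq x_1\leq1$ of the $x_1$-axis, and the sheets are $\{x_1=0,\,y_2=0\}$ and $\{x_1=1,\,y_2=0\}$. For $0\leq s\leq 1$, replace the first sheet by the Lagrangian
\[
x_1=s\,a'(y_1)b(x_2),\qquad y_2=-s\,a(y_1)b'(x_2),
\]
where $a,b\geq0$ have compact support. Choose $b$ so that its only critical point in $\{b>0\}$ is a nondegenerate maximum $b(0)=1$. Choose $a$ so that $a'\geq-\eta$, and so that the only critical point of $a'$ in $\{a'\geq1\}$ is a nondegenerate maximum $a'(0)=1+\eta$.

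The sheets meet where $x_2=0$ and $sa'(y_1)=1$. So the homotopy creates one pair of double points, along the given arc. The conformally symplectic maps $(x_1,y_1,x_2,y_2)\mapsto(x_1,\kappa^2y_1,\kappa x_2,\kappa y_2)$ preserve both sheets. For small $\eta$ and $\kappa$ they move the homotopy into any given neighborhood of the arc.
\end{proof}

\section{Background: Casson handles}\label{sec:casson}

\subsection{Standard disks}
Let $h=D^2\times D^2$ be a $2$-handle. A generic proper immersed disk in $h$ is \textbf{standard} if it is ambiently isotopic to the core with some local kinks added.

\begin{lemma}\label{lem:standard}
Any generic proper immersed disk in $h$ bounded by the attaching circle becomes standard after finitely many finger moves.
\end{lemma}

\begin{proof}
By Smale--Hirsch theory, such disks are classified up to regular homotopy by the signed count of double points. So the given disk is regularly homotopic to a standard one. A generic regular homotopy consists of isotopies, finger moves and inverse finger moves. By general position of the arcs, the finger moves can all be done first. Hence suitable finger moves on the given disk and on a standard disk produce isotopic results.

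The complement of a standard disk has fundamental group generated by a meridian. So every finger move on it is isotopic to a trivial one, and a trivial finger move adds two kinks of opposite sign.
\end{proof}

A regular neighborhood $k\subset h$ of a standard disk is a \textbf{kinky handle}. For each double point there is an \textbf{accessory $2$-handle} in $h\setminus\Int k$, attached to $k$ along a loop through that point. These handles are disjoint, and their union with $k$ is isotopic to a thinner copy of $h$. Replace each accessory handle by a kinky handle inside it, and repeat. After $n$ stages we have a \textbf{Casson tower}. The union of all the stages, with the boundary outside the attaching region removed, is a \textbf{standardly embedded Casson handle}. By Freedman \cite{Fr}, every Casson handle is homeomorphic to $D^2\times\R^2$ relative to its attaching region.

\subsection{Topological isotopy}
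The next fact is used in the same way in \cite{Go05}.

\begin{lemma}\label{lem:isotopy}
Let $H'\subset H$ be obtained by replacing each $2$-handle of a $2$-handlebody $H$ with a standardly embedded Casson handle. Then the identity of $\Int H$ is isotopic, through topological embeddings, to a homeomorphism onto $\Int H'$. This homeomorphism maps each handle into a small neighborhood of itself.
\end{lemma}

\begin{proof}
After an isotopy that matches the attaching regions, Freedman's theorem gives a homeomorphism $e$ that is the identity on the $0$- and $1$-handles and takes each open $2$-handle $h$ onto its Casson handle $CH$. Let $D\subset CH$ be the image of the core. It lies in a finite tower $T$.

Up to a collar, $h$ is obtained from $T$ by adding $2$-handles, so $\pi_1(T\setminus D)\to\pi_1(h\setminus D)$ is onto. This map factors through $\pi_1(CH\setminus D)=\Z$, and therefore $\pi_1(h\setminus D)=\Z$. Locally flat disks in $B^4$ with the same boundary and with infinite cyclic group are ambiently isotopic rel boundary \cite{CP}. So $D$ is isotopic to the core. By uniqueness of normal bundles \cite[\S9.3]{FQ}, the restriction of $e$ to a copy of $H$ with thinner handles is isotopic to the inclusion. Since $\Int H$ can be shrunk into that copy, the lemma follows.
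\end{proof}

For Theorem \ref{thm:C} we also need Quinn's handle straightening theorem, in the following form.

\begin{theorem}[{\cite[\S2.2]{Qu}, \cite[\S8.1]{FQ}, \cite[\S5]{Go05}}]\label{thm:quinn}
Suppose the interior of a $2$-handlebody is topologically embedded in a smooth $4$-manifold. After thinning the handles and performing an arbitrarily small isotopy, the embedding is smooth on the $0$- and $1$-handles, and the image of each $2$-handle contains a smoothly embedded Casson handle with the same framed attaching circle.
\end{theorem}

\section{Balanced Lagrangian disks}\label{sec:model}

On an immersed Lagrangian disk the form $\Theta$ has a primitive. The \textbf{action} of a double point is the difference between the values of the primitive at its two preimages. We call the disk \textbf{balanced} if all the actions are zero.

This condition is needed to iterate Casson's construction. The action is the symplectic area of any disk spanning a loop through the double point, so it obstructs making the next stage Lagrangian. In higher dimensions, Eliashberg and Murphy \cite{EMu} adjust actions by means of a loose Legendrian end. We show that in dimension four a single stabilization of the boundary is enough.

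\subsection{A local model}
We start from the known observation that a stabilized zero section can be drawn with positive slope everywhere.

\begin{lemma}\label{lem:zigzag}
There are a stabilization $\Lambda\subset J^1S^1$ of the zero section, which agrees with the zero section over an open interval $S\subset S^1$, and a function $\mu\colon S^1\to\R$, such that $p+\mu'(q)>0$ on $\Lambda$.
\end{lemma}

\begin{proof}
Draw a zigzag whose three branches have positive slope, with the middle branch the steepest. The front rises to the first cusp, runs back and down to a second cusp below height zero, and then rises to rejoin the zero section. So $p\geq0$ on $\Lambda$, and $p\geq p_0>0$ on the part of $\Lambda$ over some interval $I$. Choose $\mu'$ with integral zero, positive outside $I$ and greater than $-p_0$ on $I$.
\end{proof}

The conclusion is unchanged if we multiply $p$, $z$ and $\mu$ by a positive constant. In the rest of this section, fronts are formed from this knot $\Lambda$.

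\begin{lemma}[Local model]\label{lem:model}
Fix a compact interval $J\subset\R_+$, a number $\eta>0$, and any $c\in\R$. Let
\[
Q=\{t\in J,\ |u|<\eta,\ |v|<\eta\}\subset T^*(\R_+\times S^1).
\]
For every sufficiently large $M$, and then every sufficiently small $\kappa>0$, the following holds. The annulus with front $\kappa e^{Mt}z$ is smoothly isotopic in $Q$, relative to a neighborhood of its boundary, to an embedded Lagrangian annulus on which the integral of $\beta$ from one end to the other is larger by $c$.
\end{lemma}

\begin{proof}
We will wind the annulus along an immersed curve in the $(t,u)$-plane, and use the coordinate $v$ to keep its sheets apart.

\textbf{Step 1 (the plane curve).} Choose intervals $J''\subset\Int J'$ and $J'\subset\Int J$. Modify the $t$-axis along $J''$, inside $J'\times(-\eta,\eta)$, to an immersed curve $\gamma$ with rotation number zero and $\int_\gamma u\,dt=c$. For this, insert many curls of one sign and equally many much smaller curls of the other sign, and adjust their sizes.

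By Whitney's theorem, $\gamma$ is regularly homotopic to the axis through curves of the same form, with varying area. Thicken this homotopy to a family of area-preserving immersions
\[
\iota_s\colon J\times(-\eta',\eta')\to J\times(-\eta,\eta),\qquad 0\leq s\leq1.
\]
Here $\iota_0$ is the inclusion, $\iota_1$ extends $\gamma$, and every $\iota_s$ is the inclusion for $t\notin J''$. If $\eta'$ is small, there is an $\ell>0$ such that any two distinct points with the same image under some $\iota_s$ satisfy
\begin{equation}\label{eq:far}
t,t'\in J'\quad\text{and}\quad|t-t'|\geq\ell.
\end{equation}

\textbf{Step 2 (separating the levels).} Let $0<p_-\leq p+\mu'\leq p_+$ on $\Lambda$. Take $M$ with $e^{M\ell}>p_+/p_-$, and put $\eps=\kappa e^{Mt}$. Let $\chi(t)$ equal $1$ on $J'$ and $0$ near $\partial J$. By Lemma \ref{lem:front}, the given annulus is isotopic to the embedded Lagrangian $A$ with front $\eps\chi\mu+\eps z$. For small $\kappa$ this isotopy stays in $\{|u|<\eta',\,|v|<\eta\}$. Over $J'$ we have $v=\eps(t)(p+\mu')$ on $A$. So two points of $A$ that satisfy \eqref{eq:far} have different values of $v$.

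\textbf{Step 3 (winding).} Let $\iota_s$ act on $(t,u)$ and fix $(q,v)$. By Step 2, each of these local symplectomorphisms is injective on $A$. The images of $A$ therefore form an isotopy of embedded Lagrangian annuli. The form $\iota_1^*\beta-\beta$ is closed, vanishes near both ends, and has integral $c$ from one end to the other. So $\iota_1(A)$ is the required annulus.
\end{proof}

\subsection{Balancing the double points}

\begin{proposition}\label{prop:balanced}
Let $V\subset X$ be an exact Weinstein domain, and let $h\subset X\setminus\Int V$ be a smoothly embedded $2$-handle attached to $V$. Then $h$ contains a standard immersed disk $L$, with at least one double point, that is Lagrangian, balanced, and tangent to the Liouville field near $\partial L\subset\partial V$.
\end{proposition}

\begin{proof}
\textbf{Step 1 (a standard Lagrangian disk).} Isotope the attaching circle to a Legendrian knot $\Lambda_0$. Use the coordinates of \S\ref{subsec:fronts} near it, with $\partial V=\{t=1\}$. Thin and straighten $h$ so that its part in $\{t\leq1+2\delta\}$ is $\{|p|,|z|\leq\eta_0\}$, for some $\eta_0>0$ and $0<\delta<1/2$. Insert the knot $\Lambda$ of Lemma \ref{lem:zigzag}, scaled so that
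\begin{equation}\label{eq:small}
|p|<\eta_0\quad\text{and}\quad|z|<\eta_0\delta/4\qquad\text{on }\Lambda.
\end{equation}

Consider the cylinder over $\Lambda$. We have $\oint_\Lambda\Theta=0$, because $V$ is exact. Stabilizing $\Lambda_0$ changes the class in $\pi_1GL_2(\C)=\Z$ that appears in Theorem \ref{thm:GL} by $\pm1$, with either sign available. So we may assume that $\Lambda_0$ was chosen to make this class zero.

Apply Theorem \ref{thm:GL} in $O=\Int h\setminus\{t\leq1+\delta\}$, and perturb the result to be generic. Then apply Lemmas \ref{lem:standard} and \ref{lem:finger} in $O$. We obtain a standard Lagrangian disk $f\colon D^2\to h$ with $n\geq1$ double points, whose part in $\{t\leq1+\delta\}$ is the cylinder over $\Lambda$. Call this part of the disk the collar. Let $x_j,y_j\in D^2$ be the preimages of the $j$th double point.

\textbf{Step 2 (sliding the double points).} Choose heights $1<t_1<\dots<t_n<t_{n+1}=1+\delta/2$. Join each $x_j$ to a point of height $t_j$ in the collar. Use disjoint embedded arcs in $D^2$ that avoid the points $y_i$ and meet the collar only over the interval $S$.

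In a Weinstein neighborhood of each arc, a cut-off cotangent lift gives a Hamiltonian isotopy that preserves the sheet containing the arc and carries the double point to its far end. Apply these isotopies and reparametrize. Now $x_j$ lies in the collar at height $t_j$, while $y_j$ is still outside the collar in $D^2$. The other sheets of the disk enter $\{t\leq1+\delta\}$ only over $S$. They meet the zero section $\{u=v=0\}$ only at the points $f(x_j)$.

We can therefore choose intervals $J_j\subset(t_j,t_{j+1})$ and $\eta>0$ so that the boxes $Q_j$ of Lemma \ref{lem:model} lie in $h$ and miss all the other sheets.

\textbf{Step 3 (changing the actions).} Let $a_j$ be the integral of $f^*\Theta$ from $x_j$ to $y_j$. Define $c_1,\dots,c_n$ by
\[
c_j+c_{j+1}+\dots+c_n=a_j\qquad(1\leq j\leq n).
\]
Take $M$ large enough for Lemma \ref{lem:model} to apply to every pair $(Q_j,c_j)$. Fix a function $\eps_0$ on $[1,1+\delta/2]$, with $\eps_0>0$ and $\eps_0'>0$, that equals $t$ near $1$ and $e^{Mt}$ on each $J_j$. For small $\kappa$, extend $\kappa\eps_0$ to a function $\eps$ on $[1,1+\delta]$ with
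\[
0<\eps\leq t,\qquad0<\eps'\leq4/\delta,\qquad\eps=t\ \text{ near }1+\delta.
\]

Replace the collar, which has front $tz$, by the Lagrangian with front $\eps z$. It lies in $h$ by \eqref{eq:small}, and it is tangent to the Liouville field near $\partial V$. Nothing changes over $S$, where $z=0$. So no intersections are created, and the actions are the same as before. Linear interpolation from $t$ to $\eps$ shows that the smooth isotopy class is also the same.

Finally, with $\kappa$ small enough, apply Lemma \ref{lem:model} in each $Q_j$ with the constant $c_j$. This again preserves the double points and the smooth isotopy class. On the boxes, $\Theta$ equals $-\beta$ up to an exact form. A path from $x_j$ to $y_j$ crosses $Q_j,\dots,Q_n$, so the new action is $a_j-(c_j+\dots+c_n)=0$.
\end{proof}

\section{Construction of convex domains}\label{sec:construction}

\subsection{Attaching handles to K\"ahler domains}
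We need a version of Lemma \ref{lem:weinstein} in $\C^2$. The proof uses the concentrated holomorphic functions of Duval and Sibony \cite{DS}. Adding two such functions with matching phases is an idea from Gayet's work on immersed Lagrangians \cite{Ga}. The additional point here is to control the topology of a superlevel set.

\begin{proposition}\label{prop:kahler}
If $P$ is attached exactly to a K\"ahler domain $V\subset\C^2$, then $V\cup P$ has arbitrarily small regular neighborhoods that are rationally convex K\"ahler domains.
\end{proposition}

\begin{proof}
Write $V=\{\varphi\leq0\}$ with $\varphi=\Phi-\Rea g_1$. Fix a small $\delta>0$. The domain we construct will contain $\{\varphi\leq-\delta\}\cup P$ in its interior. This suffices, since we can first replace $V$ by a slightly larger sublevel set. Extend $P$ into $V$ along the Liouville flow, to a submanifold $P^+$ ending on $\{\varphi=-3\delta\}$. The function $F$ is defined on $V\cup P$, equals $\Ima g_1$ near $V$, and is a primitive of $\Theta$ on $P^+$.

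\textbf{Step 1 (a potential along $P$).} Choose a Lagrangian surface $R$ that contains $P^+$ in its interior and retracts onto it. Extend $F|_{P^+}$ to a primitive of $\Theta|_R$. Let $f\geq0$ be a $C^2$-small function on $R$ with zero set $P^+$. Along the arcs of $P^+$, if there are any, we require its transverse Hessian to be positive. Since $R$ is totally real, $\Phi-f+iF$ extends from $R$ to a function $g_2$ with $\bar\partial g_2$ vanishing to infinite order on $R$. Put $\psi=\Phi-\Rea g_2$.

For a vector $e$ tangent to $R$ we have $d\psi(ie)=-(\Theta-dF)(e)=0$, and
\[
\operatorname{Hess}\psi(ie,ie)=4|e|^2-\operatorname{Hess}f(e,e)>0.
\]
Hence, near $P^+$, the function $\psi$ is at least a positive multiple of the squared distance to $R$, and its zero set is $P^+$. Along the interior of $P^+$ it has a Morse--Bott minimum.

\textbf{Step 2 (an entire function).} Choose cutoff functions $\chi_1$ and $\chi_2$, supported close to $\{\varphi\leq3\delta\}$ and $P^+$ respectively, and equal to $1$ near these sets. For large $k$ put
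\[
\tilde s=\chi_1e^{kg_1}+\chi_2e^{kg_2}.
\]
We measure functions with the weight $e^{-k\Phi}$, so the two terms have sizes $\chi_1e^{-k\varphi}$ and $\chi_2e^{-k\psi}$. Each exponential is exponentially small where its cutoff varies, and $\bar\partial g_2$ is flat along $R$. So $\bar\partial\tilde s$ and its derivatives have size $O(k^{-\infty})$.

H\"ormander's estimate for the weight $e^{-2k\Phi}$ gives an entire function $s$ such that $s-\tilde s$ has weighted $L^2$ norm $O(k^{-\infty})$. By elliptic estimates on balls of radius $k^{-1/2}$, its size is $O(k^{-\infty})$ uniformly on $\C^2$, and the same holds for its first derivatives on compact sets. Define
\[
\varphi_k=\Phi-\tfrac1k\log|s|,\qquad\eta=k^{-3},\qquad W=\{z\in\C^2:\varphi_k\leq\eta\}.
\]
For large $k$, the set $W$ lies in any given neighborhood of $V\cup P$.

Let $K=\{\varphi\leq-\delta\}\cup P^+$. On $P^+$ the two terms of $\tilde s$ have the same argument $kF$, and the second has size $1$. On $\{\varphi\leq-\delta\}$ the first term has argument $kF$ and size at least $e^{k\delta}$, while the second has size at most $1$. Therefore
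\begin{equation}\label{eq:phase}
K\subset\Int W\qquad\text{and}\qquad\Rea(e^{-ikF}s)>0\ \text{ on }K.
\end{equation}

\textbf{Step 3 (a vector field).} Near the part of $P^+$ where $g_1$ is defined, write $g_2-g_1=x+iy$, so that $x=\varphi-\psi$. Along $P^+$ we have $x=\varphi$ and $y=0$, and $d(x+iy)$ is complex linear and nonzero. So we can choose a tubular neighborhood of $P^+$ such that, in this region, $x$ is constant and $y$ is linear on the fibers.

Let $N$ be the fiberwise Euler field. Let $\partial_x$ be a field tangent to $P^+$ with $\partial_xx=1$ and $\partial_xy=0$. Let $b(x)\geq 0$ equal $1$ for $x\leq\delta$ and $0$ for $x\geq2\delta$, and extend it by zero along the rest of $P$. Put
\[
\Xi=CN+b\,\partial_x.
\]
Let $T$ be the tube $\{\psi\leq\psi_0\}$ with the part $\{x<-2\delta\}$ removed. Since $\psi$ is Morse--Bott, we have $N\psi\geq\psi$, $|\partial_x\psi|\leq C_0\psi$ and $y^2\leq C_0\psi$ near $P^+\cap T$. Take $C=C_0+1$, and then $\psi_0<\delta$ so small that these bounds hold on $T$, that $\chi_2=1$ on $T$, and that $C^2C_0\psi_0\leq1/2$. Then
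\[
\Xi\psi\geq\psi\ \text{ on }T,\qquad\Xi\varphi\geq1\ \text{ on }T\cap\{x\leq\delta\}.
\]
Extend $\Xi$ over $\{|\varphi|\leq\delta\}$ so that $\Xi\varphi>0$ there. None of these choices depends on $k$.

\textbf{Step 4 (transversality).} We claim that $\Xi\varphi_k>0$ on $\{\varphi_k=\eta\}$ for large $k$. On this set, $\varphi_k$ agrees to first order with $\tilde\varphi=\Phi-\frac1k\log|\tilde s|$, up to an error $O(k^{-\infty})$. So it is enough to show that $\Xi\tilde\varphi\geq\eta/2$ there.

Outside $T$ the second term of $\tilde s$ is exponentially small. There $\tilde\varphi$ is $C^1$-close to $\varphi$, and the claim holds. On $T\setminus\{x\leq\delta\}$ the first term is exponentially small. There $\tilde\varphi=\psi+O(k^{-\infty})$ in $C^1$, and the claim follows from $\Xi\psi\geq\psi$.

On $T\cap\{x\leq\delta\}$ put $E=e^{-k(x+iy)}$ and $a=E/(1+E)$. Then
\[
\tilde\varphi=\psi-\tfrac1k\log|1+E|,\qquad\Xi\tilde\varphi=\Xi\psi+\Rea\big(a(1+iCy)\big).
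\]

\emph{Case (i): $\psi\leq3\eta$.} Then $k|y|=O(k^{-1/2})$, so $E$ and $a(1+iCy)$ have argument close to zero. The last term above is therefore positive. Also $|1+E|\geq1$, so $\Xi\psi\geq\psi\geq\tilde\varphi\geq\eta/2$.

\emph{Case (ii): $\psi\geq3\eta$.} Then $|1-a|^2=e^{-2k(\psi-\tilde\varphi)}\leq e^{-k\psi}$. Using $2\Rea a=1-|1-a|^2+|a|^2$, we get
\[
2\Rea\big(a(1+iCy)\big)\ \geq\ 1-e^{-k\psi}+|a|^2-2C|y||a|\ \geq\ 1-e^{-k\psi}-C^2C_0\psi.
\]
The right side is concave in $\psi$, vanishes at $0$, and is positive at $\psi_0$ for large $k$. So it is nonnegative, and $\Xi\tilde\varphi\geq\psi\geq3\eta$. This proves the claim.

\textbf{Step 5 (conclusion).} Put $O=\{\varphi\leq\delta\}\cup T$. Every trajectory of $\Xi$ in $O\setminus K$ reaches or converges to $K$ in backward time, and leaves $O$ in forward time. We have $K\subset\Int W$ and $W\subset\Int O$, so by Step 4 each trajectory crosses $\partial W$ exactly once, transversally. Thus $W$ has smooth boundary and is isotopic to $O$ along these trajectories. They are short when $\delta$ and $\psi_0$ are small, so $W$ is a regular neighborhood.

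The inclusion $K\subset W$ is a homotopy equivalence, so by \eqref{eq:phase} the function $s$ has a logarithm near $W$. Hence $W$ is a K\"ahler domain, with $g=\frac1k\log s+\eta$.

Finally, let $w\notin W$. The entire function
\[
s(z)-s(w)\,e^{2k(z-w)\cdot\bar w}
\]
vanishes at $w$. Its second term has size $|s(w)|e^{-k|w|^2}e^{-k|z-w|^2}<e^{-k\eta}$, so the function has no zero on $W$. A Taylor polynomial at $w$ of high degree has the same two properties. So $W$ is rationally convex.
\end{proof}

\subsection{Convex Casson handles}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Push $H$ into its interior, and work in that interior with a primitive $\Theta$ of $\omega$. By a \textbf{convex domain} we mean an exact Weinstein domain or, if $X=\C^2$, a K\"ahler domain. Regular neighborhoods are formed with Lemma \ref{lem:weinstein} in the first case and with Proposition \ref{prop:kahler} in the second, where they are rationally convex.

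The $0$- and $1$-handles of $H$ form a regular neighborhood of a graph. Place small round Darboux balls at the vertices, and make the edges radial near them. Adding small loops to an edge changes the integral of $\Theta$ over it by any prescribed amount. In dimension four this is achieved by a $C^0$-small isotopy. So we may assume that the edges are attached exactly. After an isotopy of $H$, the union of its $0$- and $1$-handles is then a convex domain $W_0$.

Suppose that we have a convex domain $W_n$ with finitely many disjoint smooth $2$-handles attached. For $n=0$ these are the $2$-handles of $H$. Proposition \ref{prop:balanced} gives a balanced standard Lagrangian disk in each of them. Let $L$ be the union of these disks.

Take a Darboux chart at each double point, using the affine chart if $X=\C^2$. Each sheet is the graph, over its tangent plane, of the differential of a function that vanishes to third order. Cut these functions off near the origin. This is a $C^1$-small change that makes both sheets linear and leaves the actions equal to zero.

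Let $V$ be the union of $W_n$ with a small round ball at each double point. The sheets are tangent to the radial Liouville fields of the balls. Because $L$ is balanced, the additive constant in the function $F$ on each ball can be chosen to match the primitive of $\Theta$ on both sheets at once. So the embedded surface $L\setminus\Int V$ is attached exactly to $V$. Let $W_{n+1}$ be a convex regular neighborhood of $V\cup L$.

An arbitrarily small isotopy, supported near $\partial W_n\cup L$, carries the union of $W_n$ with thin kinky handles around $L$ to $W_{n+1}$. It carries the accessory handles to $2$-handles attached to $W_{n+1}$, and the induction continues.

Let $\Psi_n$ be the composition of the first $n$ of these small isotopies. Then $\Psi_n^{-1}(W_n)$ is the union of $W_0$ with an $n$-stage Casson tower in each $2$-handle of $H$. These towers extend one another. In the limit they define a manifold $H'$ as in Lemma \ref{lem:isotopy}. Choose the supports thin enough that $\Psi_n$ is eventually constant on every compact subset of $\Int H'$, and $\Psi_n^{-1}$ is eventually constant on every $W_m$. Running the isotopies in succession then carries $\Int H'$ onto $U=\bigcup W_n$. Lemma \ref{lem:isotopy} completes the proof.
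\end{proof}

\begin{remark}\label{rem:control}
The isotopies $\Psi_n$ can be taken uniformly small. The first isotopy of the proof and the homeomorphism of Lemma \ref{lem:isotopy} keep each handle near itself and the handles adjacent to it. So for $X=\C^2$, the homeomorphism $\Int H\to U$ moves points by at most a universal multiple of the largest diameter of a handle.
\end{remark}

\subsection{Passing to a limit of surfaces}

\begin{lemma}\label{lem:approx}
Let $f\colon\Sigma\to\C^2$ be a locally flat embedding of a closed surface, and let $\eps>0$. There are a locally flat embedding $f'$ within distance $\eps$ of $f$, and a rationally convex compact set $W$ in the $\eps$-neighborhood of $f(\Sigma)$, such that $f'(\Sigma)\subset\Int W$.
\end{lemma}

\begin{proof}
The surface has a normal disk bundle \cite[\S9.3]{FQ}. A fine handle decomposition of $\Sigma$ makes a thin such bundle into a topologically embedded $2$-handlebody with small handles. Apply Theorem \ref{thm:quinn}. By Freedman's theorem, the union of the smooth $0$- and $1$-handles with the Casson handles contains a locally flat embedding $f_1$ of $\Sigma$ close to $f$.

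By compactness, $f_1(\Sigma)$ meets only finitely many stages of the Casson handles. A finite tower is built on its attaching region from $1$- and $2$-handles. So $f_1(\Sigma)$ lies in the interior of a smoothly embedded $2$-handlebody $H$ that is close to $f(\Sigma)$ and has small handles. Let $e\colon\Int H\to U$ be given by Theorem \ref{thm:B}. By Remark \ref{rem:control}, the embedding $f'=e\circ f_1$ is close to $f$. Its image lies in the interior of some $W_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f_0$ be the given embedding, and fix a metric on $\Sigma$. Apply Lemma \ref{lem:approx} repeatedly, with constants $\eps_n$, to obtain $(f_n,W_n)$ from $f_{n-1}$. Take $\eps_1$ arbitrarily small. For $n\geq1$ choose $\eps_{n+1}\leq\eps_n/2$ so small that
\begin{enumerate}
\item the closed $2\eps_{n+1}$-neighborhood of $f_n(\Sigma)$ lies in $W_n$;
\item $|f_n(x)-f_n(y)|>4\eps_{n+1}$ whenever $d(x,y)\geq1/n$.
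\end{enumerate}
The maps $f_n$ converge to a map $f_\infty$ that is within $2\eps_{n+1}$ of $f_n$ for every $n$. It is injective by (2), and its image lies in every $W_n$ by (1). Conversely, $W_n$ lies within $3\eps_n$ of $f_\infty(\Sigma)$. So $f_\infty(\Sigma)=\bigcap W_n$, and an intersection of rationally convex sets is rationally convex.
\end{proof}

\section{Homology spheres of contact type}\label{sec:spheres}

\subsection{Lagrangian concordances}
Let $(Y,\alpha)$ be a closed contact $3$-manifold. A \textbf{concordance} from a Legendrian knot $\Lambda_-$ to a Legendrian knot $\Lambda_+$ is a properly embedded annulus in $([1,\infty)\times Y,\,d(t\alpha))$ that is the cylinder over $\Lambda_-$ near $t=1$ and the cylinder over $\Lambda_+$ for large $t$. The following is a form of Dimitroglou Rizell's approximation theorem \cite{DR}. We derive it from Lemma \ref{lem:front}.

\begin{proposition}\label{prop:concordance}
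Let $K_-$ and $K_+$ be smoothly concordant knots in $Y$. Then there is an embedded Lagrangian concordance from a Legendrian knot smoothly isotopic to $K_-$ to a Legendrian knot smoothly isotopic to $K_+$. Every sufficiently negative framing of $K_-$ occurs as the contact framing of the first knot.
\end{proposition}

\begin{proof}
\textbf{Step 1 (a totally real concordance).} Choose Legendrian representatives $\Lambda_\pm$, a smooth concordance $A$ between them, and a compatible cylindrical almost complex structure $J$. Let $e$ be the normal Euler number of $A$ relative to the contact framings. Let $c$ be the Chern number of the ambient tangent bundle along $A$, relative to the tangent framings of the two cylinders. By Lai's formulas, the positive and negative complex points of $A$ have total indices $(e+c)/2$ and $(e-c)/2$.

A stabilization changes $e$ by one, with opposite signs at the two ends, and changes $c$ by either sign at our choice. So we can arrange that $e=c=0$. The Eliashberg--Harlamov cancellation theorem (see \cite{Fo}) then makes $A$ totally real by a compactly supported isotopy.

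\textbf{Step 2 (a normal form).} Parametrize $A$ by $(t,q)\in[1,\infty)\times S^1$, using the coordinates of \S\ref{subsec:fronts} on the two cylinders. Let $\sigma=a\,dt+b\,dq$ be the restriction of $-\lambda$ to $A$. It vanishes on both cylinders.

By polar decomposition, each tangent plane of $A$ is $PE$, where $E$ is a Lagrangian plane and $P$ is positive Hermitian. The Lagrangian plane $JE$ is transverse to $A$, because $Pw=Jw'$ with $w,w'\in E$ forces $\langle Pw,w\rangle=0$. The symplectic form identifies $JE$ with $T^*A$. The Darboux--Weinstein theorem now identifies a neighborhood of $A$ with a neighborhood of the graph of $\sigma$ in $(T^*A,-d\beta)$. On the cylinders we can take this to be the identification of \S\ref{subsec:fronts}. So the neighborhood contains
\[
\mathcal N=\{|u-a|<\eta,\ |v-b|<\eta\}
\]
for some $\eta>0$.

Put $B(t,q)=\chi(t)\int_1^ta(\tau,q)\,d\tau$, where $\chi$ decreases very slowly from $1$ to $0$ beyond the support of $\sigma$. Then $B$ vanishes near both ends, and $|B_t-a|<\eta/2$.

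\textbf{Step 3 (a staircase).} Divide $S^1$ into intervals $[q_j,q_{j+1}]$ of length $\delta$, and put
\[
m_j(t)=\int_{q_j}^{q_{j+1}}(B_q-b)\,dq.
\]
There is a constant $C$, independent of $\delta$, with $|m_j|<C\delta$ and $|m_j'|<C\delta$.

Call an embedded, smoothly unknotted Legendrian arc in $\{|p|\leq1,\,|z|\leq2\}$ a \textbf{step} if it runs from $z=0$ to $z=1$ and is horizontal near its ends. By Legendrian approximation there is a step over any interval. Choose steps $\zeta_j^+$ and $\zeta_j^-$ over two disjoint subintervals of $(q_j,q_{j+1})$, and extend each horizontally. Over $[q_j,q_{j+1}]$, take the Lagrangian with front
\[
B(t,q_j)+\int_{q_j}^qb(t,q')\,dq'+\big(m_j(t)+C\delta t\big)\,\zeta_j^+-C\delta t\,\zeta_j^-.
\]

At $q_{j+1}$ this front has the value $B(t,q_{j+1})$, and near both endpoints its slope is $b$. So the pieces fit together smoothly. The coefficients of the steps never vanish, and neither do their derivatives. By Lemma \ref{lem:front}, the result is an embedded Lagrangian annulus.

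Near $t=1$, and for $t$ beyond the supports of $B$ and $\sigma$, the front is $t$ times a fixed front. So the ends are cylinders over Legendrian knots, and these are smoothly isotopic to $\Lambda_\pm$. In between we have $u=B_t+O(\delta)$ and $v=b+O(\delta)$, so this part lies in $\mathcal N$ for small $\delta$. This is the required concordance.

We are free to stabilize one of the steps any number of times. Each stabilization lowers the contact framing at the bottom by one.
\end{proof}

\subsection{Embedding Mazur manifolds}
The stabilizations in Proposition \ref{prop:concordance} usually change the result of attaching a handle. They do not change it for a knot that cancels a $1$-handle, and this is what we exploit.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Give $V=S^1\times B^3$ its standard Weinstein structure. Every knot that generates $\pi_1(S^1\times S^2)$ is smoothly concordant to $S^1\times\{\mathrm{pt}\}$, by \cite{DNPR,Yi}. So, for any sufficiently negative framing of $K$, Proposition \ref{prop:concordance} gives a Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$, where $\Lambda_-$ represents $K$ and $\Lambda_+$ is smoothly isotopic to $S^1\times\{\mathrm{pt}\}$. We choose the contact framing of $\Lambda_-$ to exceed the given framing by one.

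Enlarge $V$ by a collar $[1,T]\times\partial V$ that contains the nontrivial part of the concordance, and attach a Weinstein $2$-handle along $\Lambda_+$. Whatever its framing, this handle cancels the $1$-handle smoothly. So the resulting Weinstein domain $B$ is diffeomorphic to the $4$-ball. Its boundary is a fillable contact $S^3$, hence the standard one. By \cite{Gr,El,McD}, the completion of $B$ is symplectomorphic to $(\R^4,\omega_{st})$.

The concordance and the core of the handle together form an embedded Lagrangian disk in $B\setminus\Int V$. It is attached exactly to $V$ along $\Lambda_-$. By Lemma \ref{lem:weinstein}, the union of $V$ and this disk has a regular neighborhood $W\subset\R^4$ that is a Weinstein domain. A Lagrangian disk is attached with framing one less than the contact framing, so $W$ is the required Mazur manifold.

By Myers \cite{My}, we can choose $K$ to have hyperbolic complement. The homology spheres $\partial W$ are Dehn fillings of this complement along infinitely many slopes. By Thurston's Dehn surgery theorem, all but finitely many of them are hyperbolic, and infinitely many are distinct.
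\end{proof}

\begin{remark}
By \cite[Theorem 1.5]{CE15}, these Mazur manifolds are isotopic to strictly pseudoconvex, rationally convex domains. The complement of $W$ in a large ball is a Liouville homology cobordism from $\partial W$ to $S^3$. If $\partial W\neq S^3$, it has no Weinstein structure: a homology cobordism to $S^3$ without $3$-handles forces its lower end to be simply connected \cite{DLVW}.
\end{remark}

\subsection{An obstruction}
We use Heegaard Floer homology over $\Z/2$. The idea is to exchange a rational homology ball for its complement in $S^4$, as in a cork twist.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Suppose that $b_1(W)=0$ and $b_2(W)>0$. Reorder the $2$-handles so that those attached first form a basis for the rational first homology of the $1$-handlebody. This gives a Weinstein subdomain $W_0$ that is a rational homology ball, and at least one further Weinstein $2$-handle $h\subset\R^4$ attached to it. Let $(Y,\xi)=\partial W_0$. The complement $C=S^4\setminus\Int W_0$ is a rational homology ball containing $h$. Write $\overline C$ for $C$ with the opposite orientation, so that $\partial\overline C=Y$.

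The contact class $c^+(\xi)\in HF^+(-Y)$ is nonzero and is killed by $U$ \cite{OS05}. There is a strong symplectic cobordism from $(Y,\xi)$ to the standard $S^3$. By Echeverria's naturality theorem \cite{Ec}, transferred to Heegaard Floer homology as in \cite{MT}, the class $c^+(\xi)$ lies in the image of every power of $U$. So it is the lowest element in the image of $HF^\infty$. The $\mathrm{spin}^c$ structure of $\xi$ is restricted from $S^4$, and therefore extends over $\overline C$. A rational homology ball induces a grading-preserving isomorphism on $HF^\infty$, and its boundary has correction term zero \cite[\S9]{OS03}. It follows that
\begin{equation}\label{eq:nonzero}
F^+_{\overline C}\big(c^+(\xi)\big)\neq0\quad\text{in }HF^+(S^3)
\end{equation}
for this $\mathrm{spin}^c$ structure.

Let $T$ be the Stein cobordism from $(Y,\xi)$ given by $h$ and by a second Weinstein handle along a meridian of the attaching circle of $h$. In $\overline C\cup T$, the two copies of the core of $h$ form a sphere of square zero. The second handle gives a sphere that meets it transversally once. So $\overline C\cup T$ has an $S^2$-bundle over $S^2$ as a connected summand, and the upper end $(Y',\xi')$ of $T$ is a rational homology sphere.

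By Plamenevskaya \cite[Lemma 1]{Pl}, $(Y',\xi')$ has a concave filling $Z$ with $b_2^+(Z)>1$ whose mixed map takes the generator of $HF^-(S^3)$ to $c^+(\xi')$. The cobordism $T$ takes $c^+(\xi')$ to $c^+(\xi)$ \cite{OS05}. By \eqref{eq:nonzero} and the composition law, the closed manifold $\overline C\cup T\cup Z$ has a nonzero Ozsv\'ath--Szab\'o invariant. But it is a connected sum of two manifolds with $b_2^+>0$, which contradicts \cite[Theorem 1.3]{OS06}.

Finally, $W$ has the homotopy type of a $2$-complex. So if it is simply connected and $b_2(W)=0$, it is contractible.
\end{proof}

\end{document}
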